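# Overlap-free rewriting for one-relator algebras

Claude

*Autonomous unpublished manuscript*

**Abstract –** A monomial order may orient a noncommutative polynomial $f$ into a rule that overlaps itself. We replace this rule by infinite rewriting systems without critical branchings, whose generators are the jets or the matrix entries of a solution of $f=0$. We prove Cohn's Freiheitssatz for associative algebras in every characteristic greater than the degree of $f$ in the eliminated variable. In these characteristics, and in characteristic zero, we solve Makar-Limanov's problem: $f$ takes values of rank $o(N)$ on $N\times N$ matrices. More generally, every matrix is within rank $o(N)$ of a value of $f$. In characteristic zero we obtain the bound $O(\sqrt N)$ for scalar matrices, and a bound independent of $N$ for all but finitely many scalars.

**M.S.C. 2020 –** 16S15, 16R30, 15A24, 68Q42.

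## 1. Introduction

Rewriting gives a basis of a one-relator algebra when the relation can be oriented without self-overlaps [3]. Shirshov used this to prove the Freiheitssatz for Lie algebras [13]. For associative algebras, a monomial order need not provide such an orientation. For instance, the leading word of $[x_1,x_2]^2+x_1$ is always a square. Two basic questions about a nonconstant polynomial $f\in\mathbf k\langle x_1,\dots,x_m\rangle$ have resisted this approach.

The first is Cohn's conjecture [4] that, if $f$ involves $x_m$, then $x_1,\dots,x_{m-1}$ remain free modulo $f$. Makar-Limanov proved it in characteristic zero by constructing an algebraically closed skew field [10], see also [8]. In positive characteristic it was, to our knowledge, not known for general polynomials of small degree even that the quotient is nonzero.

The second question, also due to Makar-Limanov, asks whether the rank of a value of $f$ on $N\times N$ matrices can be an arbitrarily small fraction of $N$. The closest work we know is by Rowen and Vishne [12]. For homogeneous $f$, they obtain diagonal values with all but boundedly many diagonal entries prescribed. For general $f$ their values are only triangular, which does not bound the rank.

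Our rewriting systems are reminiscent of a principle of Malbos and Ren [11], developed for algebras in [5]. The orientation of the relations need not come from a monomial order. One may choose it so that there are no critical branchings, and then prove termination by a function adapted to the rules. Here we change the generators, so that the source of a rule is selected by its position and not by a leading word of $f$.

We now describe the results and the plan of the article. Throughout, $f$ involves $x_m$, and $d\geq1$ is the largest number of occurrences of $x_m$ in a word of $f$. We consider the hypothesis
$$\operatorname{char}\mathbf k=0\quad\text{or}\quad\operatorname{char}\mathbf k>d.\tag{H}$$

### Polygraphs without overlaps

In Section 2 we solve polynomial equations in a field with operators. For derivations in characteristic zero this goes back to Janet, Ritt and Kolchin [6, 7]. In positive characteristic, divided powers of derivations lead to inconsistent rules. We let the ring of symmetric functions act instead. It is a polynomial ring, so the rules do not overlap. It is also self-dual, so it defines a noncommutative product.

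### The Freiheitssatz

In Section 3 we solve $f=0$ in Puiseux series equipped with this product.

**Theorem A.** *Under* (H), *the map $\mathbf k\langle x_1,\dots,x_{m-1}\rangle\to\mathbf k\langle x_1,\dots,x_m\rangle/(f)$ is injective.*

In characteristic zero this is Makar-Limanov's theorem, and the idea of solving equations by a Newton procedure in a deformed algebra of functions is his. We bound the denominators of the exponents by the Tschirnhaus transformation, as in Abhyankar's proof of the Newton–Puiseux theorem [1].

### Values on matrices

For $B\in M_N(\mathbf k)$, set
$$\delta(B):=\min\{\operatorname{rk}(f(A)-B)\mid A\in M_N(\mathbf k)^m\}.$$
In Section 4 we represent our series by band matrices and truncate them, as is done for amenable algebras [2].

**Theorem B.** *Suppose that $\mathbf k$ is algebraically closed and that* (H) *holds. Then*
$$\lim_{N\to\infty}\ \max_{B\in M_N(\mathbf k)}\delta(B)/N=0.$$

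The case $B=0$ answers Makar-Limanov's question. A second rewriting system, on the entries of the truncated matrices, gives sharper bounds.

**Theorem C.** *Suppose that $\mathbf k$ is algebraically closed of characteristic zero. There exist a constant $C$ and a finite set $\Sigma\subset\mathbf k$ such that, for all $N$,*

1. *$\delta(cI_N)\leq C\sqrt N$ for every $c\in\mathbf k$;*
2. *$\delta(cI_N+J)\leq C$ for every $c\in\mathbf k\setminus\Sigma$ and every nilpotent $J\in M_N(\mathbf k)$.*

We do not settle either question when $0<\operatorname{char}\mathbf k\leq d$.

### Conventions and notations

Algebras are unital. The *order* of a nonzero commutative polynomial is the least degree of its monomials. We write $\Delta g=\sum g_{(1)}\otimes g_{(2)}$ for coproducts, and $J_j(c)$ for the Jordan block of size $j$ with eigenvalue $c$.

## 2. Polygraphs without overlaps

In this section we isolate the rewriting systems that we need, and use them to construct generic zeros.

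### 2.1. Triangular polygraphs

**2.1.1. Definition.** Let $R$ be a commutative ring. A *triangular polygraph* over $R$ consists of a set $Y$ of commuting generators, a subset $Y_0$, and one rule $y\to T_y\in R[Y]$ for each $y\in Y_0$. We require a function $\varphi$ from $Y$ to a well-ordered set such that $T_y$ involves only generators $y'$ with $\varphi(y')<\varphi(y)$.

The sources are distinct generators, so there are no critical branchings. The function $\varphi$ ensures termination. Convergence takes the following form.

**2.1.2. Lemma.** *The map $R[Y\setminus Y_0]\to R[Y]/(y-T_y\mid y\in Y_0)$ is an isomorphism.*

*Proof.* By recursion on $\varphi$, define a morphism of $R$-algebras $\mathrm{nf}:R[Y]\to R[Y\setminus Y_0]$ by $\mathrm{nf}(y)=y$ for $y\notin Y_0$ and $\mathrm{nf}(y)=\mathrm{nf}(T_y)$ for $y\in Y_0$. It is a retraction and it kills the relations. By induction on $\varphi$, each $y-\mathrm{nf}(y)$ lies in the ideal they generate. ∎

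### 2.2. Fields with operators

**2.2.1. Self-dual Hopf algebras.** Let $\Lambda$ be one of the following connected graded Hopf algebras.

- In any characteristic, the algebra $\mathbf k[h_1,h_2,\dots]$ of symmetric functions, with $\deg h_n=n$, $\Delta h_n=\sum_i h_i\otimes h_{n-i}$, and the Hall scalar product.
- In characteristic zero, $\mathbf k[y]$, with $y$ primitive of degree $1$ and $\langle y^i,y^j\rangle=i!\,\delta_{ij}$.

In both cases the scalar product is symmetric and nondegenerate in each degree, and the product and coproduct are adjoint. For symmetric functions this holds over $\mathbb Z$, see [9, I.4 and I.5, Ex. 25].

Fix a homogeneous basis $(b_\lambda)$ of $\Lambda$, with dual basis $(b^\lambda)$, and put $|\lambda|=\deg b_\lambda$. Let $g^\perp$ be the adjoint of multiplication by $g$. Adjointness gives
$$\Delta g=\sum_\lambda b^\lambda\otimes b_\lambda^\perp g,\qquad g^\perp(h\tilde h)=\sum (g_{(1)}^\perp h)(g_{(2)}^\perp\tilde h).\tag{1}$$

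**2.2.2. $H$-algebras.** Set $H=\Lambda\otimes\Lambda$, and write $g'=g\otimes1$ and $g''=1\otimes g$. An *$H$-algebra* is a commutative $\mathbf k$-algebra $R$ with an $H$-module structure such that
$$\theta(ab)=\sum(\theta_{(1)}a)(\theta_{(2)}b),$$
and such that elements of positive degree kill $1$. An *$H$-field* is an $H$-algebra that is a field. By (1), $\Lambda\otimes\Lambda$ is an $H$-algebra, with $g\otimes h$ acting as $g^\perp\otimes h^\perp$.

The action extends to every localization of $R$. Indeed, it defines an algebra morphism $a\mapsto(\theta\mapsto\theta a)$ to the convolution algebra $\operatorname{Hom}(H,R)$. Since $H$ is connected, an element of this algebra is invertible when its value at $1$ is, so the morphism extends. The module axiom is an equality of two algebra morphisms with values in $\operatorname{Hom}(H\otimes H,-)$, so it persists.

**2.2.3. Jets.** The algebra $H$ is a polynomial ring. Let $\Theta$ be its set of monomials, ordered by degree and then lexicographically. This is a well-order compatible with multiplication.

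For an $H$-field $K$, the free $H$-algebra over $K$ on one element $u$ is $K\{u\}=K[u_\theta\mid\theta\in\Theta]$, where $u_\theta=\theta u$. The *leader* of a nonconstant polynomial is the greatest variable that it involves.

**2.2.4. Proposition.** *Assume* (H). *Let $\Phi\in K\{u\}$ be nonconstant of degree at most $d$. Let $\Psi$ be an irreducible factor of $\Phi$ that involves the leader of $\Phi$, and let $\nu$ be its multiplicity. There exist an $H$-field $L\supseteq K$ and $z\in L$ such that $\Phi(z+u)$ has order exactly $\nu$.*

*Proof.* Let $u_\eta$ be the leader and $S=\partial\Psi/\partial u_\eta$. By (H), $S\neq0$, so $\Psi$ does not divide $S$. Hence
$$R:=K[u_\theta\mid\theta\leq\eta][S^{-1}]/(\Psi)$$
is a domain.

Let $\theta\neq1$ be in $\Theta$. We claim that
$$\theta\Psi=S\,u_{\theta\eta}+T_\theta,$$
where $T_\theta$ involves only variables smaller than $u_{\theta\eta}$. Expand $\theta\Psi$ by the iterated coproduct. The terms in which all of $\theta$ acts on a single variable add up to $\sum_{\zeta\leq\eta}(\partial\Psi/\partial u_\zeta)u_{\theta\zeta}$. The other terms involve only variables indexed in degree less than $\deg\theta\eta$. This proves the claim.

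The monomials $\theta\eta$ are pairwise distinct. Thus the rules $u_{\theta\eta}\to-S^{-1}T_\theta$, for $\theta\neq1$, form a triangular polygraph over $R$ on the generators $u_\zeta$ with $\zeta>\eta$. By Lemma 2.1.2,
$$K\{u\}[S^{-1}]/(\theta\Psi\mid\theta\in\Theta)$$
is a polynomial ring over $R$. It is an $H$-algebra, since the ideal is $H$-stable. Let $L$ be its fraction field and $z$ the class of $u$.

A polynomial in the $u_\theta$ with $\theta\leq\eta$ vanishes at $z$ exactly when $\Psi$ divides it. So $\Psi(z)=0$, $S(z)\neq0$ and $(\Phi/\Psi^\nu)(z)\neq0$. The assertion follows. ∎

**2.2.5. Remark.** It matters that $H$ is a polynomial ring. For divided powers of a derivation in characteristic $p$, one has $\partial^{(p-1)}\partial=0$. The rule $\partial u\to b$ then forces the relation $\partial^{(p-1)}b=0$ on the coefficients.

## 3. Roots of noncommutative polynomials

In this section we deform the product of an $H$-field, solve equations in the resulting algebra, and prove Theorem A.

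### 3.1. Star products

**3.1.1. Puiseux series.** For an $H$-algebra $R$, put $\mathcal P(R)=\bigcup_{e\geq1}R((\hbar^{1/e}))$, with $H$ acting on coefficients. Let $v$ be the $\hbar$-adic valuation. Besides the commutative product, we consider
$$a*b:=\sum_\lambda\hbar^{|\lambda|}\,(b_\lambda'\,a)\,\big((b^\lambda)''\,b\big).$$
This is a Drinfeld twist. The element $\mathcal J=\sum\hbar^{|\lambda|}b_\lambda\otimes b^\lambda$ satisfies
$$(\Delta\otimes1)\mathcal J=\mathcal J_{13}\mathcal J_{23},\qquad(1\otimes\Delta)\mathcal J=\mathcal J_{12}\mathcal J_{13}.$$
Since $H$ is commutative, both $(a*b)*c$ and $a*(b*c)$ are obtained by applying $\mathcal J_{12}\mathcal J_{13}\mathcal J_{23}$ to $a\otimes b\otimes c$ and multiplying. So $*$ is associative. It has unit $1$, and the powers of $\hbar$ are central. Noncommutative polynomials are evaluated in $\mathcal P(R)$ using $*$.

**3.1.2. Symbols.** We recall the action of the Heisenberg double of $\Lambda$ on $\Lambda$. For homogeneous $g,h\in\Lambda$, put
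$$\operatorname{Op}(g\otimes h):=\hbar^{(\deg g+\deg h)/2}\,h\circ g^\perp,$$
where $h$ acts by multiplication. By (1), $g^\perp\circ h=\sum_\lambda((b^\lambda)^\perp h)\circ(b_\lambda^\perp g)^\perp$. In the term indexed by $\lambda$, the total degree drops by $2|\lambda|$. Therefore
$$\operatorname{Op}(\alpha)\operatorname{Op}(\beta)=\operatorname{Op}(\alpha*\beta)\qquad(\alpha,\beta\in\Lambda\otimes\Lambda).\tag{2}$$

**3.1.3. Lemma.** *The generators $a_1,\dots,a_m$ of the free $H$-algebra $\mathbf k\{a_1,\dots,a_m\}$ generate a free associative algebra under $*$.*

*Proof.* Suppose that $P(a_1,\dots,a_m)=0$ with $P\neq0$. Specialize the $a_i$ to elements of $\Lambda\otimes\Lambda$, apply (2), and set $\hbar=1$. We find that $P$ vanishes on all finite sums of operators $h\circ g^\perp$.

The operator $h\circ(b^\lambda)^\perp$ kills the elements of degree less than $|\lambda|$. It sends $b_\lambda$ to $h$ and kills the other basis vectors of degree $|\lambda|$. By induction on the degree, such sums realize any linear map on a finite-dimensional subspace of $\Lambda$.

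Let $x_{i_n}\cdots x_{i_1}$ be a word of maximal length in $P$, and let $e_0,\dots,e_n\in\Lambda$ be linearly independent. Choose operators $X_i$ such that, for $1\leq j\leq n$, the vector $X_ie_{j-1}$ is $e_j$ if $i=i_j$ and is $0$ otherwise. The coefficient of $e_n$ in $P(X)e_0$ is the coefficient of the chosen word, a contradiction. ∎

### 3.2. The Newton procedure

**3.2.1. Equations.** For an $H$-field $K$, let $\mathcal E(K)$ be the set of series in $\mathcal P(K\{u\})$ all of whose coefficients have degree at most $d$. For $F\in\mathcal E(K)$, we write $F^{(j)}$ for its homogeneous part of degree $j$. When $v(F)\geq0$, we write $\bar F$ for its coefficient of $\hbar^0$.

Let $L\supseteq K$ be an $H$-field and $w\in\mathcal P(L)$. We define $F(w)\in\mathcal P(L)$ and $F(w+u)\in\mathcal E(L)$ by substitution, using the commutative product. These series converge because the degrees are bounded. Substitution commutes with $H$, and hence with $*$. Translation by $w$ commutes with the derivatives $\partial/\partial u_\theta$.

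**3.2.2. Lemma.** *Let $F\in\mathcal E(K)$ lie in $K\{u\}[[\hbar^{1/e}]]$, and suppose that $\bar F$ has order $1$. Then $F$ has a root in $\hbar^{1/e}L[[\hbar^{1/e}]]$ for some $H$-field $L\supseteq K$.*

*Proof.* Let $\ell$ be the linear part of $\bar F$, and put $w=\sum_{n\geq1}w_n\hbar^{n/e}$. The coefficient of $\hbar^{n/e}$ in $F(w)$ is $\ell(w_n)$ plus an expression in $w_1,\dots,w_{n-1}$. Solve these equations successively by Proposition 2.2.4, and take the union of the extensions. ∎

**3.2.3. Theorem.** *Assume* (H). *Every $F\in\mathcal E(K)$ that involves $u$ has a root in $\mathcal P(L)$ for some $H$-field $L\supseteq K$.*

*Proof.* We first prove the following statement by induction on $\mu\geq1$: *if $v(F)=0$ and $\bar F$ has order $\mu$, then $F$ has a root of positive valuation.* The case $\mu=1$ is Lemma 3.2.2.

Let $\mu\geq2$, and let $\Gamma$ be the part of degree $\mu$ of $\bar F$. By (H), there is a product $E$ of $\mu-1$ partial derivatives with $E\Gamma\neq0$. The reduction of $EF$ has order $1$, so $EF$ has a root of positive valuation. We translate $F$ by this root and enlarge $K$. This leaves $\bar F$ unchanged and gives $(EF)(0)=0$.

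If $F(0)=0$, we are done. Otherwise
$$\gamma:=\min_{j<\mu}\frac{v(F^{(j)})}{\mu-j}$$
is a positive rational number. Put
$$G(u):=\hbar^{-\mu\gamma}F(\hbar^\gamma u)=\sum_j\hbar^{(j-\mu)\gamma}F^{(j)}.$$
Then $v(G)=0$. The polynomial $\Phi:=\bar G$ has degree $\mu$ and top part $\Gamma$. Moreover $\Phi\neq\Gamma$ and $(E\Phi)(0)=0$.

Apply Proposition 2.2.4 to $\Phi$, obtaining $\Psi$, $\nu$ and $z$. Suppose that $\nu=\mu$. Then $\Phi=\kappa(\ell+b)^\mu$, with $\ell$ a linear form and $\kappa,b\in K$. Hence $E\Phi=\kappa_1(\ell+b)$ and $E\Gamma=\kappa_1\ell$ for some $\kappa_1\in K$, which is nonzero. The equality $(E\Phi)(0)=0$ gives $b=0$, contradicting $\Phi\neq\Gamma$.

So $1\leq\nu<\mu$. By induction, $G(z+u)$ has a root $w$ of positive valuation. Then $\hbar^\gamma(z+w)$ is a root of $F$ of positive valuation. This proves the statement.

Now let $F$ be arbitrary, and let $j\geq1$ be maximal with $F^{(j)}\neq0$. For large $r$, the series $\hbar^{rj-v(F^{(j)})}F(\hbar^{-r}u)$ has valuation $0$, and its reduction is homogeneous of degree $j$. The statement applies to it. ∎

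**3.2.4. Proof of Theorem A.** Take for $\Lambda$ the algebra of symmetric functions. Let $K$ be the fraction field of $\mathbf k\{a_1,\dots,a_{m-1}\}$, and set
$$F(u):=f(a_1,\dots,a_{m-1},u)\in K\{u\}[[\hbar]].\tag{3}$$
This series lies in $\mathcal E(K)$. By Lemma 3.1.3, applied to $f-f|_{x_m=0}$, it involves $u$. Let $w\in\mathcal P(L)$ be a root.

Sending $x_i$ to $a_i$ for $i<m$, and $x_m$ to $w$, defines a morphism from $\mathbf k\langle x_1,\dots,x_m\rangle/(f)$ to $(\mathcal P(L),*)$. By Lemma 3.1.3, it is injective on $\mathbf k\langle x_1,\dots,x_{m-1}\rangle$. ∎

## 4. Values on matrices

In this section $\mathbf k$ is algebraically closed and (H) holds. We turn the roots of Section 3 into finite matrices.

The function $\delta$ is invariant under conjugation and subadditive under direct sums, and it satisfies $|\delta(B)-\delta(\tilde B)|\leq\operatorname{rk}(B-\tilde B)$. The inequality $\operatorname{rk}(f(A)-B)\leq r$ is a system of polynomial equations in $A$. By the Nullstellensatz, we may therefore bound $\delta(B)$ using matrices $A$ over any extension field of $\mathbf k$.

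### 4.1. Band operators

**4.1.1. The Taylor representation.** Let $L$ be an $H$-field, let $e\geq1$, and put $t=\hbar^{1/2e}$. Let $\mathcal B$ be the algebra of series $\sum_{n\geq0}t^nW_n$, where $W_n$ is an $L$-linear operator on $L\otimes\Lambda$ that changes degrees by at most $n$.

For $a\in L$, put
$$\tau(a):=\sum_{\lambda,\mu}(b_\lambda'b_\mu''a)\,b^\lambda\otimes b^\mu.$$
This lies in the completion of $L\otimes\Lambda\otimes\Lambda$, where $H$ acts on the last two factors only. Its scalar product with $\theta\in H$ is $\theta a$. By adjointness, $\tau$ is multiplicative and commutes with $H$. By (2), the continuous $\mathbf k((t))$-linear extension of $\operatorname{Op}\circ\,\tau$ is an algebra morphism
$$\rho:(L((t)),*)\to\mathcal B[t^{-1}].$$
It sends $L[[t]]$ into $\mathcal B$. If $a$ has leading term $a_0t^n$, then $\rho(a)$ has leading term $a_0t^n\,\mathrm{id}$.

**4.1.2. Proposition.** *Let $\mathcal O$ be a finite-dimensional commutative $\mathbf k$-algebra, let $b\in\mathcal O$, and let $B$ be the matrix of multiplication by $b$. Suppose that $f(x)=b$ has a solution in $\mathcal P(L)\otimes\mathcal O$. Then*
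$$\inf_n\ \delta(B^{\oplus n})/n=0.$$
*If $\Lambda=\mathbf k[y]$, then $\delta(B^{\oplus n})=O(\sqrt n)$.*

*Proof.* Choose $e$ and $r\geq0$ such that $\rho(x_i)=t^{-r}Y_i$ with $Y_i\in\mathcal B\otimes\mathcal O$. Write $f=\sum_{j\leq D}f_j$ as a sum of homogeneous components. Then
$$\sum_jt^{r(D-j)}f_j(Y)=t^{rD}b.\tag{4}$$

The algebra $\mathcal B$ acts on $\prod_{a\geq0}t^a(L\otimes\Lambda_{\leq a})$. Let $V_n$ be the quotient by the submodule of terms with $a\geq n$. The kernel of $t$ on $V_n$ has dimension
$$\kappa_n=\dim\Lambda_{\leq n-1}=\dim V_n-\dim V_{n-1}.$$
For operators on $V_n\otimes\mathcal O$, write $\approx$ when their difference has rank $O(\kappa_n)$, with a constant independent of $n$.

Choose an invertible operator $T\approx t$, and put $A_i=T^{-r}Y_i$. Since $t$ commutes with $Y_i$, we have $TY_i\approx Y_iT$, and hence $T^{-1}Y_i\approx Y_iT^{-1}$. By (4),
$$T^{rD}f(A)\approx\sum_jt^{r(D-j)}f_j(Y)=t^{rD}b\approx T^{rD}b.$$
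Thus $\delta(B^{\oplus\dim V_n})=O(\kappa_n)$.

The partition function grows subexponentially, and so does $\dim V_n$. Therefore $\liminf\kappa_n/\dim V_n=0$, which gives the first assertion. For $\Lambda=\mathbf k[y]$, we have $\dim V_n=n(n+1)/2$ and $\kappa_n=n$. Intermediate multiplicities are reached by adding at most $n$ arbitrary blocks. ∎

### 4.2. Density of the values

**4.2.1. Lemma.** *For every $j\geq1$ and $\varepsilon>0$, there exists $n$ such that $\delta(J_j(c)^{\oplus n})\leq\varepsilon jn$ for all $c\in\mathbf k$.*

*Proof.* First fix $c$. With $F$ as in (3), let $w$ be a root of $F-c$, and put $G(u)=F(w+u)-c$. Let $\mu$ be minimal with $G^{(\mu)}\neq0$, so that $1\leq\mu\leq d$.

By Theorem 3.2.3, there exists $z_1$ with $G^{(\mu)}(z_1)=1$. Let $\ell$ be the linear part of $G^{(\mu)}(z_1+u)$. Euler's identity gives $\ell(z_1)=\mu$, which is nonzero by (H). So $\ell\neq0$.

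Let $\sigma$ be a central variable. In $G(\sigma z_1+\sigma^2z_2+\cdots)$, the coefficient of $\sigma^\mu$ is $1$. For $i\geq1$, the coefficient of $\sigma^{\mu+i}$ is $\ell(z_{i+1})$ plus an expression in $z_1,\dots,z_i$. By Theorem 3.2.3, we can make any finite number of these coefficients vanish. We obtain a solution of $f(x)=c+\sigma^\mu$ in $\mathcal P(L)\otimes\mathbf k[\sigma]/(\sigma^{\mu j})$.

Multiplication by $c+\sigma^\mu$ on $\mathbf k[\sigma]/(\sigma^{\mu j})$ has matrix $J_j(c)^{\oplus\mu}$. By Proposition 4.1.2, $c$ belongs to one of the sets
$$U_n:=\{c\mid\delta(J_j(c)^{\oplus n})\leq\varepsilon jn\}.$$

Each $U_n$ is constructible, by Chevalley's theorem. The preceding argument also applies to a transcendental $c$, over the algebraic closure of $\mathbf k(c)$. So some $U_n$ is cofinite. Each of the finitely many remaining scalars lies in some other $U_{n'}$. Since $U_n\subseteq U_{n''}$ whenever $n$ divides $n''$, a common multiple of these indices works. ∎

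**4.2.2. Proof of Theorem B.** Fix $\varepsilon>0$ and $M\geq1$. Let $n$ satisfy Lemma 4.2.1 for all $j\leq M$. Write $B\in M_N(\mathbf k)$, up to conjugation, as the direct sum of the companion matrices of its invariant factors.

A companion matrix of size $s>M$ differs in rank at most $1$ from a nilpotent Jordan block. This block differs in rank at most $s/M$ from a direct sum of nilpotent Jordan blocks of size at most $M$. The invariant factors of degree at most $M$ all divide the largest one among them.

Hence $B$ is within rank $2N/M$ of a matrix with at most $M+1$ eigenvalues, whose Jordan blocks have size at most $M$. Group the blocks of each type into packets of $n$. The blocks left over have total size at most $(M+1)M^2n$. Therefore
$$\delta(B)\leq2N/M+\varepsilon N+(M+1)M^2n.$$
The theorem follows, since $\varepsilon$ and $M$ are arbitrary. ∎

### 4.3. Bounded rank

In this subsection $\mathbf k$ has characteristic zero and $\Lambda=\mathbf k[y]$. Then $\partial_1=y'$ and $\partial_2=y''$ are commuting derivations. Let $P=d/dy$, and let $Q$ be multiplication by $y$. We have
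$$a*b=\sum_n\frac{\hbar^n}{n!}\,\partial_1^na\;\partial_2^nb,\qquad\rho(a)=\sum_{i,j}\frac{\hbar^{(i+j)/2}}{i!\,j!}\,(\partial_1^i\partial_2^ja)\,Q^jP^i.$$
Operators are written as matrices in the basis $1,y,y^2,\dots$.

**4.3.1. Simple roots.** With $F$ as in (3), put
$$\gamma=\min_{j\geq1}v(F^{(j)})/j\geq0,\qquad G(u)=F(\hbar^{-\gamma}u).$$
Then $v(G)\geq0$, and $\Phi=\bar G$ is nonconstant. View $\Phi$ as a polynomial in its leader, over the field generated by $K$ and the other variables. It has finitely many critical values. Let $\Sigma$ be the set of those that lie in $\mathbf k$.

Choose $e$ with $e\gamma\in\mathbb Z$. Put $t=\hbar^{1/2e}$, $r=2e\gamma$ and $R=rd$. The polynomial
$$g:=f(x_1,\dots,x_{m-1},t^{-r}x_m)$$
has coefficients in $t^{-R}\mathbf k[t]$.

Let $c\in\mathbf k\setminus\Sigma$. The factors of $\Phi-c$ that involve the leader are simple. By Proposition 2.2.4 and Lemma 3.2.2, there exists $w\in L[[t]]$ such that $G(w)=c$ and the linear part of $G(w+u)$ has valuation $0$. Put $X_i=\rho(a_i)$ for $i<m$, and $X_m=\rho(w)$. Then $X_i\in\mathcal B$ and $g(X)=c$.

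**4.3.2. Lemma.** *Let $\mathcal L(Z)$ be the part of $g(X_1,\dots,X_{m-1},X_m+Z)$ that is linear in $Z$. Put $D_1Z=ZQ-QZ$ and $D_2Z=PZ-ZP$. Then*
$$\mathcal L=t^\nu\chi(D_1,D_2)+O(t^{\nu+1}),$$
*where $-R\leq\nu\leq0$ and $\chi$ is a nonzero polynomial over $L$ of degree at most $R$.*

*Proof.* The linear part of $G(w+u)$ is a finite sum $\sum_\kappa U_\kappa*u*\tilde U_\kappa$, with $U_\kappa\in t^{-R}L[[t]]$ and $\tilde U_\kappa\in L[[t]]$. Correspondingly, $\mathcal L(Z)=\sum_\kappa\rho(U_\kappa)Z\rho(\tilde U_\kappa)$.

The operators $D_1$ and $D_2$ commute, and
$$ZQ^jP^i=\sum_{\alpha,\beta}(-1)^\beta\binom j\alpha\binom i\beta Q^{j-\alpha}P^{i-\beta}D_1^\alpha D_2^\beta Z.$$
It follows that
$$\mathcal L(Z)=\sum_{\alpha,\beta}t^{-e(\alpha+\beta)}\rho(\ell_{\alpha\beta})\,D_1^\alpha D_2^\beta Z,\qquad\ell_{\alpha\beta}:=\frac{(-1)^\beta\hbar^{\alpha+\beta}}{\alpha!\,\beta!}\sum_\kappa U_\kappa*\partial_1^\beta\partial_2^\alpha\tilde U_\kappa.$$
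The exponential formula for $*$ gives, with the same coefficients,
$$\sum_\kappa U_\kappa*u*\tilde U_\kappa=\sum_{\alpha,\beta}\ell_{\alpha\beta}*\partial_1^\alpha\partial_2^\beta u.$$
The left-hand side has valuation $0$, so some $\ell_{\alpha\beta}$ has valuation at most $0$.

Let $\nu$ be the minimum of the numbers $\operatorname{ord}_t\ell_{\alpha\beta}-e(\alpha+\beta)$. Each of them is at least $e(\alpha+\beta)-R$. Thus $-R\leq\nu\leq0$, and the minimum is attained only for $\alpha+\beta\leq R$. The leading coefficient of each $\rho(\ell_{\alpha\beta})$ is a scalar, and the lemma follows. ∎

**4.3.3. Proposition.** *For $c\in\mathbf k\setminus\Sigma$ and $J\in M_N(\mathbf k)$ nilpotent, $\delta(cI_N+J)\leq4R$.*

*Proof.* We may assume that $N>2R$. Let $\hat X_i$ be the upper left $N\times N$ corner of $X_i$, and put $I=\{0,\dots,N-2R-1\}$. Consider
$$Z=\sum_{n>R}t^nZ_n,$$
where the entries $z_{n,i,j}$ of the $N\times N$ matrices $Z_n$ are indeterminates. We will choose their values so that
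$$\Omega:=g(\hat X_1,\dots,\hat X_{m-1},\hat X_m+Z)-cI_N-t^{R+1}J$$
vanishes on $I\times I$.

*The equations.* The coefficient of $t^s$ in $g(X)$ is a sum of products of band matrices of total width at most $s+R$. For $s\leq R$, its entries on $I\times I$ therefore involve only indices less than $N$, and they are unaffected by truncation. The same holds for the coefficient of $t^s$ in $\mathcal L$ when $s\leq0$. Finally, a term of $\Omega$ that contains $Z_n$ and a second factor from $Z$ has order at least $n+1$ in $t$.

Consequently, on $I\times I$, the coefficients of $t^s$ in $\Omega$ vanish for $s\leq\nu+R$. For $n>R$, the coefficient of $t^{\nu+n}$ is
$$\chi(D_1,D_2)Z_n+\text{a polynomial in the entries of the }Z_{n'}\text{ with }n'<n.\tag{5}$$

*The orientation.* We have
$$(D_1Z)_{ij}=Z_{i,j+1}-Z_{i-1,j},\qquad(D_2Z)_{ij}=(i+1)Z_{i+1,j}-jZ_{i,j-1}.$$
Choose the monomial $D_1^\alpha D_2^\beta$ of $\chi$ for which $(\alpha+\beta,\beta)$ is lexicographically greatest. Put
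$$\varphi(z_{n,i,j}):=(n,\,i+j,\,i),$$
ordered lexicographically. In the entry $(i,j)$ of (5), the generator $z_{n,i+\beta,j+\alpha}$ appears linearly. Its coefficient is a nonzero multiple of $(i+1)\cdots(i+\beta)$. All other generators in this entry have smaller $\varphi$.

Orient this equation as a rule with source $z_{n,i+\beta,j+\alpha}$. Distinct equations have distinct sources, so we obtain a triangular polygraph over $L$. By Lemma 2.1.2, the equations have a solution in $L$.

*Conclusion.* For this solution, $\Omega$ is supported on $2R$ rows and $2R$ columns, so it has rank at most $4R$. The matrix $t^{R+1}J$ is conjugate to $J$ over the field $L((t))$. Hence $\delta(cI_N+J)\leq4R$. ∎

**4.3.4. Proof of Theorem C.** The second assertion is Proposition 4.3.3, and it implies the first for $c\notin\Sigma$. For each of the finitely many $c\in\Sigma$, take a root of $F-c$ by Theorem 3.2.3, and apply Proposition 4.1.2 with $\mathcal O=\mathbf k$ and $\Lambda=\mathbf k[y]$. ∎

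**4.3.5. Examples.**

1. For $f=[x_1,x_2]$, the trace shows that $\delta(I_N)\geq1$. So the constant in the second assertion of Theorem C cannot be replaced by zero.
2. For $f=[x_1,x_2]^2+x_1$, we find $\gamma=1$ and
$$\Phi=(\partial_1a_1\,\partial_2u-\partial_2a_1\,\partial_1u)^2+a_1.$$
The only critical value is $a_1\notin\mathbf k$, so $\Sigma$ is empty. Thus $f$ takes values of bounded rank in every size, although every monomial order orients it into a rule that overlaps itself.

**4.3.6. Remark.** We do not know whether $\delta(cI_N)$ is bounded for $c\in\Sigma$. Hypothesis (H) enters at three points: the separability in Proposition 2.2.4, the choice of $E$ in Theorem 3.2.3, and Euler's identity in Lemma 4.2.1. Removing it would require a treatment of inseparable equations.

## References

1. S. S. Abhyankar, *Algebraic Geometry for Scientists and Engineers*, Amer. Math. Soc., 1990.
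2. G. Arzhantseva and L. Păunescu, Linear sofic groups and algebras, *Trans. Amer. Math. Soc.* 369 (2017).
3. G. M. Bergman, The diamond lemma for ring theory, *Adv. Math.* 29 (1978).
4. P. M. Cohn, Progress in free associative algebras, *Israel J. Math.* 19 (1974).
5. Y. Guiraud, E. Hoffbeck and P. Malbos, Convergent presentations and polygraphic resolutions of associative algebras, *Math. Z.* 293 (2019).
6. M. Janet, Sur les systèmes d'équations aux dérivées partielles, *J. Math. Pures Appl.* (8) 3 (1920).
7. E. R. Kolchin, *Differential Algebra and Algebraic Groups*, Academic Press, 1973.
8. P. S. Kolesnikov, The Makar-Limanov algebraically closed skew field, *Algebra and Logic* 39 (2000).
9. I. G. Macdonald, *Symmetric Functions and Hall Polynomials*, 2nd ed., Oxford University Press, 1995.
10. L. Makar-Limanov, Algebraically closed skew fields, *J. Algebra* 93 (1985).
11. P. Malbos and I. Ren, Shuffle polygraphic resolutions for operads, arXiv preprint, December 2020.
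12. L. H. Rowen and U. Vishne, Makar-Limanov's problem on values of polynomials on matrices, preprint, 2025.
13. A. I. Shirshov, Some algorithmic problems for Lie algebras, *Sibirsk. Mat. Zh.* 3 (1962).
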